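\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[breaklinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\n}{\{1,\ldots,n\}}
\newcommand{\m}{\{1,\ldots,m\}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Small subsets of Pythagorean powers of hypercubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Naor and Schechtman showed that Pythagorean powers of hypercubes are $N$-point subsets of $\ell_2(\ell_1)$ whose $L_1$ distortion is of order $(\log N)^{1/4}$, and conjectured that no $N$-point subset of $\ell_2(\ell_1)$ is asymptotically worse. We disprove this conjecture by finding subsets whose $L_1$ distortion is $(\log N)^{1/2-o(1)}$. The exponent $1/2$ is optimal. More generally, if $1\le p\le 2$ and $p<q<\infty$, then the largest $L_1$ distortion of an $N$-point subset of $\ell_q(\ell_p)$ is $(\log N)^{1/p-1/q+o(1)}$. The lower bound comes from a sparse metric Kwapie\'n--Sch\"utt inequality, which holds on a subspace of $M_n(\F_2)$ of dimension $n^{1+o(1)}$. The upper bound comes from a new embedding, which also shows that for $q>2$ every $N$-point subset of $L_q$ has Euclidean distortion $O_q((\log N)^{1/2-1/q}\log\log N)$.
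\end{abstract}

\maketitle

\section{Introduction}

For $p,q\in[1,\infty)$, the space $\ell_q(\ell_p)$ consists of the sequences $x=(x_1,x_2,\ldots)$ of vectors in $\ell_p$, called the rows of $x$, for which $\|x\|_{\ell_q(\ell_p)}=(\sum_t\|x_t\|_p^q)^{1/q}$ is finite. We view $M_n(\F_2)$, the space of $n$ by $n$ matrices over the field with two elements, as a set of $0/1$ matrices inside $\ell_q(\ell_p)$. When $q=2$ and $p=1$ the resulting metric space is $\ell_2^n(\F_2^n)$, the $n$-fold Pythagorean power of the Hamming cube.

Given a finite metric space $(S,d)$, let $c_p(S)$ be the infimum of those $D\ge1$ for which some $f:S\to L_p$ satisfies $d(x,y)\le\|f(x)-f(y)\|_p\le Dd(x,y)$ for all $x,y\in S$. For a metric space $X$ write
$$
c_p^N(X)\eqdef\sup\{c_p(S):\ S\subset X,\ |S|\le N\}.
$$
If $p\in[1,2]$ then $c_1(S)\le c_p(S)$, because $L_p$ embeds isometrically into $L_1$. The symbols $\lesssim,\gtrsim,\asymp$ hide universal constant factors, unless a dependence is indicated by subscripts.

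Building on the linear theorem of Kwapie\'n and Sch\"utt~\cite{KS89}, Naor and Schechtman~\cite{NS16} proved that $c_1(\ell_2^n(\F_2^n))\asymp\sqrt n$. This space has $2^{n^2}$ points, which gives the first of the two estimates
\begin{equation}\label{eq:known}
\sqrt[4]{\log N}\lesssim c_1^N(\ell_2(\ell_1))\lesssim\sqrt{\log N}.
\end{equation}
The second follows by applying to each row the theorem $c_2^N(\ell_1)\lesssim\sqrt{\log N}$ of Chang, Naor and Ren~\cite{CNR}, which sharpens~\cite{ALN08}. Naor and Schechtman asked whether the lower bound in~\eqref{eq:known} is sharp~\cite[Question~1.2]{NS16}. They conjectured that it is, and confirmed this for product sets up to lower order factors. We know of no later improvement of either side of~\eqref{eq:known}. It turns out that the conjecture fails, and that it is the upper bound that has the correct exponent.

\begin{theorem}\label{thm:pyth}
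There is a universal constant $C>0$ such that for every $N\ge3$,
$$
c_1^N(\ell_2(\ell_1))\ge e^{-C\sqrt{\log\log N}}\sqrt{\log N}.
$$
Consequently, $c_1^N(\ell_2(\ell_1))=(\log N)^{\frac12-o(1)}$.
\end{theorem}

Our examples are linear subspaces of $\ell_2^n(\F_2^n)$. They have only $2^{n^{1+o(1)}}$ points, yet their $L_1$ distortion is $n^{1/2-o(1)}$, nearly that of the entire Pythagorean power.

\subsection{Sparse metric Kwapie\'n--Sch\"utt inequalities}
Let $\{e_{jk}\}_{j,k\in\n}$ be the standard basis of $M_n(\F_2)$, and write $\rho_j\eqdef\sum_{k=1}^ne_{jk}$. The metric Kwapie\'n--Sch\"utt inequality~\cite[Theorem~1.7]{NS16} says that if $n$ is even, then every $f:M_n(\F_2)\to L_1$ satisfies
\begin{equation}\label{eq:KS}
\frac1n\sum_{j=1}^n\sum_{x\in M_n(\F_2)}\|f(x+\rho_j)-f(x)\|_1\lesssim\frac1{n^n}\sum_{k\in\n^n}\sum_{x\in M_n(\F_2)}\Big\|f\Big(x+\sum_{j=1}^ne_{jk_j}\Big)-f(x)\Big\|_1.
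\end{equation}
It was recently extended to noncommutative $L_1$ spaces by Luo, Wang and Zhou~\cite{LWZ}, and reverse inequalities for $L_p$ with $p\ge 2$ were found by Eskenazis and Gordin~\cite{EG}.

The increments on the right hand side of~\eqref{eq:KS} span a space of dimension of order $n^2$, and this is the source of the fourth root in~\eqref{eq:known}. We show that $n^{1+o(1)}$ increments suffice if one accepts a constant that grows like $n^{o(1)}$.

\begin{theorem}\label{thm:sparse}
There is a universal constant $C>0$ such that for every $n\ge2$ there exist $m\le ne^{C\sqrt{\log n}}$ and $a_1,\ldots,a_m\in M_n(\F_2)$ with the following properties. Each $a_i$ has at most one nonzero entry in every row, the span $V$ of $a_1,\ldots,a_m$ contains $\rho_1,\ldots,\rho_n$, and every $f:V\to L_1$ satisfies
\begin{equation}\label{eq:sparse}
\sum_{j=1}^n\sum_{x\in V}\|f(x+\rho_j)-f(x)\|_1\le\sum_{i=1}^m\sum_{x\in V}\|f(x+a_i)-f(x)\|_1.
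\end{equation}
\end{theorem}

The proof appears in Section~\ref{sec:sparse}. As in~\cite{NS16}, Fourier analysis reduces~\eqref{eq:sparse} to a statement about parities. The matrices $a_i$ are obtained from a locally decodable code. Codes were used for $L_1$ nonembeddability by Khot and Naor~\cite{KN06}, local testability was related to $L_1$ embeddings of Cayley graphs by Gopalan, Vadhan and Zhou~\cite{GVZ}, and local decodability was applied to the geometry of Banach spaces by Bri\"et, Naor and Regev~\cite{BNR}.

\subsection{Embeddings of finite subsets of $\ell_q(\ell_p)$ into $L_1$}
For $1\le p<q$, it follows from~\cite[Theorem~1.8]{NS16} that $c_1^N(\ell_q(\ell_p))\gtrsim(\log N)^{(1/p-1/q)/2}$. The next theorem doubles this exponent. It also shows that the new exponent is sharp whenever $\ell_p$ itself embeds into $L_1$.

\begin{theorem}\label{thm:pq}
Suppose that $1\le p<q<\infty$ and $N\ge3$. Then, for a universal constant $C>0$,
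\begin{equation}\label{eq:lower}
c_1^N(\ell_q(\ell_p))\ge e^{-C\sqrt{\log\log N}}(\log N)^{\frac1p-\frac1q}.
\end{equation}
If in addition $p\le2$, then
\begin{equation}\label{eq:upper}
c_1^N(\ell_q(\ell_p))\le c_p^N(\ell_q(\ell_p))\lesssim\Big(\frac q{q-p}\Big)^{\frac1p}(q+\log\log N)(\log N)^{\frac1p-\frac1q}.
\end{equation}
\end{theorem}

The case $p=2$ of~\eqref{eq:upper} is of independent interest. Finite subsets of $L_q$ embed isometrically into $\ell_q\subset\ell_q(\ell_2)$, so
\begin{equation}\label{eq:lewis}
\forall\,q\in(2,\infty),\qquad c_2^N(L_q)\lesssim_q(\log N)^{\frac12-\frac1q}\log\log N.
\end{equation}
The best earlier bound that we know of is $c_2^N(L_q)\lesssim q^3\sqrt{\log N}\log\log N$, due to Naor and Ren~\cite{NR}. They also record the lower bound $c_2^N(L_q)\gtrsim(\log N)^{|1/2-1/q|}$, and their nonlinear Lewis problem~\cite[Question~1.3]{NR} asks whether it is sharp. By~\eqref{eq:lewis}, for $2<q<\infty$ it is sharp up to a factor of $\log\log N$.

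We prove~\eqref{eq:upper} in Section~\ref{sec:embeddings}. Let us now deduce~\eqref{eq:lower}, and hence Theorem~\ref{thm:pyth}, from Theorem~\ref{thm:sparse}. In $\ell_q(\ell_p)$, the distance between $x$ and $x+\rho_j$ is $n^{1/p}$, while the distance between $x$ and $x+a_i$ is at most $n^{1/q}$. Applying~\eqref{eq:sparse} to an embedding of $V$ with distortion $D$ therefore gives $n\cdot n^{1/p}\le Dmn^{1/q}$. Thus, with $C$ as in Theorem~\ref{thm:sparse},
$$
c_1\big(V,\|\cdot\|_{\ell_q(\ell_p)}\big)\ge e^{-C\sqrt{\log n}}n^{\frac1p-\frac1q}\qquad\text{and}\qquad|V|\le2^m.
$$
For large $N$ take $n=\lfloor e^{-C\sqrt{\log\log N}}\log N\rfloor$. Then $m\le\log N$, so $|V|\le N$, and~\eqref{eq:lower} follows with a larger constant. Enlarging the constant once more covers the remaining values of $N$.\qed

\medskip
Theorem~\ref{thm:pq} does not give the exponent when $2<p<q$, and it does not determine the lower order factors. In particular, we leave the following question open. Remark~\ref{rem:codes} explains why a better choice of the matrices in Theorem~\ref{thm:sparse} cannot yield a positive answer through the above argument.

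\begin{question}
Is it true that $c_1^N(\ell_2(\ell_1))\asymp\sqrt{\log N}$?
\end{question}

\section{Proof of Theorem~\ref{thm:sparse}}\label{sec:sparse}

Given vectors $b,u_1,\ldots,u_m$ in a vector space over $\F_2$, call $R\subset\m$ a \emph{recovery set} for $b$ if $\sum_{i\in R}u_i=b$. The following lemma is an instance of the encoding of a polynomial by its derivatives, due to Woodruff and Yekhanin~\cite{WY} and Kopparty, Saraf and Yekhanin~\cite{KSY}. We include a proof for the parameters that we need.

\begin{lemma}\label{lem:code}
For every $r\in\N$ there exist a vector space $W$ over $\F_2$, a linearly independent set $B\subset W$ with $|B|=2^{r^2}$, and $u_1,\ldots,u_m\in W$ with $m\le2^{r^2+3r}$, such that every $b\in B$ has $2^{r^2-r}$ pairwise disjoint recovery sets, each of size at most $2^{3r}$.
\end{lemma}

\begin{proof}
Let $\F$ be the field of size $Q=2^r$, and fix a nonzero $\F_2$-linear map $\tau:\F\to\F_2$. Let $\mathcal P$ be the space of polynomials over $\F$ in $r$ variables whose degree in each variable is at most $Q-1$. Take $W$ to be the space of $\F_2$-linear maps from $\mathcal P$ to $\F_2$. The set $B$ consists of the functionals $b_a(P)=\tau(P(a))$ for $a\in\F^r$. They are linearly independent, since every function from $\F^r$ to $\F$ is represented by an element of $\mathcal P$.

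Define the Hasse derivatives $P^{(\alpha)}$ by the identity $P(y+z)=\sum_\alpha P^{(\alpha)}(y)z^\alpha$. The vectors $u_i$ are
$$
u_{y,\alpha,\lambda}(P)\eqdef\tau\big(\lambda P^{(\alpha)}(y)\big),\qquad y\in\F^r,\quad|\alpha|\le r,\quad\lambda\in\F.
$$
There are $\binom{2r}r\le4^r$ such multi-indices $\alpha$, so the number of triples $(y,\alpha,\lambda)$ is at most $2^{r^2+3r}$.

Fix $a\in\F^r$ and a nonzero $z\in\F^r$. Suppose that $P\in\mathcal P$ satisfies $P^{(\alpha)}(a+sz)=0$ whenever $s\ne0$ and $|\alpha|\le r$. The polynomial $s\mapsto P(a+sz)$ then has $Q-1$ roots of multiplicity at least $r+1$, while its degree is at most $r(Q-1)$. It therefore vanishes, and in particular $P(a)=0$. By linear algebra, there are coefficients $\lambda_{s,\alpha}\in\F$ such that
$$
\forall\,P\in\mathcal P,\qquad P(a)=\sum_{s\ne0}\sum_{|\alpha|\le r}\lambda_{s,\alpha}P^{(\alpha)}(a+sz).
$$
Applying $\tau$ shows that the triples $(a+sz,\alpha,\lambda_{s,\alpha})$ form a recovery set for $b_a$ of size at most $Q4^r=2^{3r}$. There are at least $Q^{r-1}$ lines through $a$, and distinct lines give disjoint sets.
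\end{proof}

From now on, let $r\ge10$ be the smallest integer for which $n\le2^{r^2-5r}$, and retain the notation of Lemma~\ref{lem:code}. If $r>10$ then $n>2^{r^2-7r}$, so $r\lesssim\sqrt{\log n}$ and $m\le2^{10r}n$. If $r=10$ then $m\lesssim 1$. In both cases $m\le ne^{C\sqrt{\log n}}$. Write $L=8r^2$, and note that $L\le2^r$.

\begin{lemma}\label{lem:expand}
There are $b_1,\ldots,b_n\in W$, each a sum of at most $L$ elements of $B$, such that for all $J\subset\n$ and $I\subset\m$,
$$
\sum_{j\in J}b_j=\sum_{i\in I}u_i\implies|J|\le|I|.
$$
\end{lemma}

\begin{proof}
Set $b_j=\sum_{l=1}^L\delta_{jl}\beta_{jl}$, where all the $\delta_{jl}\in\F_2$ and $\beta_{jl}\in B$ are independent and uniformly distributed. Fix $J$ with $|J|=s\ge1$, and let $Z$ be the number of distinct vectors among the $Ls$ samples $\beta_{jl}$ with $j\in J$. Conditionally on these samples, $\sum_{j\in J}b_j$ is uniform on their span, which has $2^Z$ elements. Since $Ls\le|B|/2$, each sample differs from all the preceding ones with conditional probability at least $1/2$. Hence, for every $I\subset\m$,
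$$
\Pr\Big[\sum_{j\in J}b_j=\sum_{i\in I}u_i\Big]\le\E\big[2^{-Z}\big]\le\Big(\frac34\Big)^{Ls}\le2^{-3r^2s}.
$$
The number of pairs $(J,I)$ with $|I|<|J|=s$ is at most $n^s(m+1)^s\le2^{2r^2s}$. The conclusion thus fails with probability at most $\sum_{s\ge1}2^{-r^2s}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We claim that each $b_j$ has pairwise disjoint recovery sets $R_{j1},\ldots,R_{jn}$ of size at most $2^{4r}$. Indeed, if fewer than $n$ of them have been chosen, then their union has fewer than $2^{r^2-r}$ elements. By Lemma~\ref{lem:code}, each of the at most $L$ summands of $b_j$ has a recovery set of size at most $2^{3r}$ that avoids this union. The symmetric difference of these sets is the next recovery set for $b_j$.

For $i\in\m$ define
$$
a_i\eqdef\sum_{(j,k):\ i\in R_{jk}}e_{jk}.
$$
By disjointness, $a_i$ has at most one nonzero entry in each row. If $\chi:M_n(\F_2)\to\F_2$ is linear, then
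$$
\sum_{i=1}^m\chi(a_i)u_i=\sum_{j=1}^n\sum_{k=1}^n\chi(e_{jk})\sum_{i\in R_{jk}}u_i=\sum_{j=1}^n\chi(\rho_j)b_j.
$$
Lemma~\ref{lem:expand} therefore gives
\begin{equation}\label{eq:parity}
|\{j\in\n:\ \chi(\rho_j)=1\}|\le|\{i\in\m:\ \chi(a_i)=1\}|.
\end{equation}
In particular, a functional that vanishes on $V$ vanishes on each $\rho_j$, so $\rho_1,\ldots,\rho_n\in V$. Since functionals on $V$ extend to $M_n(\F_2)$, the estimate~\eqref{eq:parity} holds for every $\chi\in V^*$.

Expand $g:V\to\R$ as $g(x)=\sum_{\chi\in V^*}\widehat g(\chi)(-1)^{\chi(x)}$. By Parseval's identity, every $v\in V$ satisfies
$$
\sum_{x\in V}(g(x+v)-g(x))^2=4|V|\sum_{\chi\in V^*:\ \chi(v)=1}\widehat g(\chi)^2.
$$
Together with~\eqref{eq:parity}, this proves~\eqref{eq:sparse} for functions with values in $\{0,1\}$. The real-valued case follows by integrating over level sets, and the $L_1$-valued case by one more integration.
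\end{proof}

\begin{remark}\label{rem:codes}
Codes cannot be avoided in Theorem~\ref{thm:sparse}. Let $a_1,\ldots,a_m$ be any matrices with at most one nonzero entry per row whose span contains $\rho_1,\ldots,\rho_n$. Choose a linear map $E:\F_2^n\to\F_2^m$ with $\sum_iE(y)_ia_i=\sum_jy_j\rho_j$. Reading off the $(j,k)$ entry expresses $y_j$ as the sum of $E(y)_i$ over the set $\{i:\ (a_i)_{jk}=1\}$. For fixed $j$ these $n$ sets are disjoint, so at least half of them have size at most $2m/n$. Thus $E$ is a smooth code with $2m/n$ queries in the sense of Katz and Trevisan~\cite{KT}, whose lower bound forces $m/n\to\infty$. Moreover, achieving $m\le n(\log n)^{O(1)}$ would produce smooth codes of length $n(\log n)^{O(1)}$ with $(\log n)^{O(1)}$ queries. As far as we know, no such codes have been constructed.
\end{remark}

\section{Embeddings}\label{sec:embeddings}

In this section $p\in[1,2]$, and $\|\cdot\|$ denotes the $\ell_p$ norm. The upper bound~\eqref{eq:upper} rests on an embedding that detects the largest of the distances between corresponding rows, while paying, roughly speaking, for only $\log N$ of them.

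\begin{proposition}\label{prop:max}
Let $S\subset(\ell_p^d)^T$ have $N\ge3$ points, where $d,T\in\N$. Fix $\gamma\ge\max\{4,\log\log N\}$ and write $\f(s)=\min\{s^p,s^\gamma\}$. There exists $f:S\to\ell_p$ such that for all $x,y\in S$ and $\theta>0$, with $v_t=\|x_t-y_t\|$,
\begin{equation}\label{eq:max}
\max_{1\le t\le T}v_t^p\lesssim\|f(x)-f(y)\|^p\lesssim\gamma^p\theta^p\Big(\log N+\sum_{t=1}^T\f\Big(\frac{v_t}\theta\Big)\Big).
\end{equation}
\end{proposition}

\begin{proof}[Proof of~\eqref{eq:upper} assuming Proposition~\ref{prop:max}]
We turn the $\ell_q$ norm into a maximum by randomly rescaling the rows, a device familiar from sketching algorithms~\cite{AKO}. By approximation, it suffices to treat $S\subset\ell_q^T(\ell_p^d)$ with $|S|=N$. Let $\omega_1,\ldots,\omega_T$ be independent random variables with values in $\{1,2,4,\ldots\}$ such that $\Pr[\omega_t\ge2^i]=2^{-iq}$ for $i\ge0$. Thus
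$$
\forall\,s>0,\qquad\min\{1,(2s)^{-q}\}\le\Pr[\omega_t\ge s]\le s^{-q}.
$$
Applying Proposition~\ref{prop:max} with $\gamma=\max\{4,2q,\log\log N\}$ to $\{(\omega_tx_t)_{t=1}^T:\ x\in S\}$ gives $f_\omega:S\to\ell_p$. We translate $f_\omega$ so that it vanishes at a fixed point of $S$.

Fix distinct $x,y\in S$ and write $v=\|x-y\|_{\ell_q(\ell_p)}$. Since $\Pr[\omega_tv_t\ge v/2]\ge(v_t/v)^q$, we have $\max_t\omega_tv_t\ge v/2$ with probability at least $1-1/e$. Also, for every $b\ge0$,
$$
\E[\f(b\omega_t)]\le b^q\int_0^\infty\frac{\f'(s)}{s^q}\,ds=\Big(\frac\gamma{\gamma-q}+\frac p{q-p}\Big)b^q\le\frac{2q}{q-p}b^q.
$$
Averaging~\eqref{eq:max} with $\theta=v(\log N)^{-1/q}$ therefore yields
$$
v^p\lesssim\E\big[\|f_\omega(x)-f_\omega(y)\|^p\big]\lesssim\frac q{q-p}\gamma^p(\log N)^{1-\frac pq}v^p.
$$
So $x\mapsto(\omega\mapsto f_\omega(x))$ is the required embedding into $L_p(\ell_p)$, a space that embeds isometrically into $L_p$.
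\end{proof}

To prove Proposition~\ref{prop:max} we subject an unknown point $x\in S$ to a sequence of random tests, and we map $x$ to the distribution of the outcomes. Each test compares one row of $x$ with a center that is computed from the earlier outcomes. When a test reveals a discrepancy, that row is read once and is never examined again. An information bound shows that only $O(\log N)$ rows are read on average, over all scales together.

The tests are built from the Mazur map. Localized Mazur maps were used for embeddings by Bartal and Gottlieb, by Krauthgamer, Petruschka and Sapir, and by Naor and Ren; see~\cite{NR} and the history given there. Here the localization is supplied by the tests themselves. The weights that we use to compute the centers are square roots of likelihoods, an idea from Bayesian statistics~\cite{WH,Zha}.

\subsection{Preliminary estimates}
Powers of vectors with nonnegative entries are taken entrywise. For two such vectors write
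$$
H_p(a,b)\eqdef\sum_i\big|a_i^{1/p}-b_i^{1/p}\big|^p.
$$
By the triangle inequality in $\ell_p$, replacing a group of coordinates by their sum does not increase $H_p$. We call this operation \emph{merging}. We shall also use the fact that unit vectors $u,u'$ in any normed space $X$ satisfy
\begin{equation}\label{eq:cone}
\forall\,\alpha,\alpha'\ge0,\qquad\|\alpha u-\alpha'u'\|_X\ge\tfrac12\max\{\alpha,\alpha'\}\|u-u'\|_X.
\end{equation}
Indeed, $\alpha\|u-u'\|_X\le\|\alpha u-\alpha'u'\|_X+|\alpha-\alpha'|\le2\|\alpha u-\alpha'u'\|_X$.

For $p=1$ the following lemma is the usual chain rule for total variation. For $p=2$ it is a known chain rule for the Hellinger distance (compare~\cite{Jay}).

\begin{lemma}\label{lem:chain}
Let $P,Q$ be the laws of two random words of length $l$ over a finite alphabet, generated letter by letter with transition probabilities $P(\cdot|h)$ and $Q(\cdot|h)$. Then
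$$
H_p(P,Q)\lesssim\sum_hP(h)H_p\big(P(\cdot|h),Q(\cdot|h)\big),
$$
where the sum is over all words $h$ of length less than $l$, and $P(h)$ is the probability of the prefix $h$.
\end{lemma}

\begin{proof}
We have $H_p(a,b)\asymp D(a,b)\eqdef\sum_i|a_i-b_i|^p/(a_i+b_i)^{p-1}$, where terms with $a_i=b_i=0$ are omitted. So it suffices to prove the lemma for $D$. Draw a word from $R=(P+Q)/2$. Along its prefixes, $\mu(h)=P(h)/(P(h)+Q(h))$ is a martingale that starts at $1/2$, and its final value $\mu_l$ satisfies $\E|\mu_l-1/2|^p=2^{-p-1}D(P,Q)$.

Given a prefix $h$, write $\mu=\mu(h)$, $a=P(\cdot|h)$ and $b=Q(\cdot|h)$. If $\mu\in\{0,1\}$, the next increment vanishes. Otherwise its conditional $p$th absolute moment is
$$
\sum_i\frac{\mu^p(1-\mu)^p|a_i-b_i|^p}{(\mu a_i+(1-\mu)b_i)^{p-1}}\le\mu D(a,b),
$$
because $\mu a_i+(1-\mu)b_i\ge\mu(1-\mu)(a_i+b_i)$. Since $R(h)\mu(h)=P(h)/2$, the lemma follows from the classical inequality $\E|\sum_kX_k|^p\le2\sum_k\E|X_k|^p$, which holds for real martingale differences when $p\in[1,2]$.
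\end{proof}

For $\xi\in\R^d$, let $\xi^\pm\in[0,\infty)^{2d}$ be the concatenation of the positive and negative parts of $\xi$. Thus $\|\xi^\pm\|=\|\xi\|$ and $\frac12\|\xi-\eta\|\le\|\xi^\pm-\eta^\pm\|\le\|\xi-\eta\|$. Define
$$
\Phi(\xi)\eqdef\|\xi\|^{\gamma-p}(\xi^\pm)^p\in\R^{2d}\qquad\text{and}\qquad\Gamma(\xi)\eqdef\frac{(1,(\xi^\pm)^p)}{1+\|\xi\|^p}\in\R^{2d+1}.
$$
The entries of $\Phi(\xi)$ sum to $\|\xi\|^\gamma$, and $\Gamma(\xi)$ is a probability vector.

\begin{lemma}\label{lem:mazur}
The following assertions hold for all $\xi,\eta\in\R^d$.
\begin{enumerate}
\item[(a)] $H_p(\Phi(\xi),\Phi(\eta))\le\gamma^p\max\{\|\xi\|,\|\eta\|\}^{\gamma-p}\|\xi-\eta\|^p$.
\item[(b)] If $\|\xi-\eta\|\ge\|\xi\|/2$, then $H_2(\Phi(\xi),\Phi(\eta))\gtrsim\|\xi\|^\gamma$.
\item[(c)] $H_p(\Gamma(\xi),\Gamma(\eta))\lesssim\|\xi-\eta\|^p$. If $\|\xi\|\le8$, then also $H_p(\Gamma(\xi),\Gamma(\eta))\gtrsim\min\{1,\|\xi-\eta\|\}^p$.
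\end{enumerate}
\end{lemma}

\begin{proof}
(a) With $\kappa=\gamma/p-1\ge1$ we have $\Phi(\xi)^{1/p}=(\|\xi\|^\kappa\xi)^\pm$. If $\|\xi\|\ge\|\eta\|$, then
$$
\big\|\|\xi\|^\kappa\xi-\|\eta\|^\kappa\eta\big\|\le\|\xi\|^\kappa\|\xi-\eta\|+(\|\xi\|^\kappa-\|\eta\|^\kappa)\|\eta\|\le(1+\kappa)\|\xi\|^\kappa\|\xi-\eta\|.
$$

(b) By homogeneity assume that $\|\xi\|=1$. If $|\|\eta\|-1|\ge1/4$, then merging all the coordinates gives $H_2(\Phi(\xi),\Phi(\eta))\ge(\|\eta\|^{\gamma/2}-1)^2\ge1/16$. Otherwise $\zeta=\eta/\|\eta\|$ satisfies $\|\xi-\zeta\|\ge1/4$. The vectors $u=(\xi^\pm)^{p/2}$ and $u'=(\zeta^\pm)^{p/2}$ have unit $\ell_2$ norm, and by H\"older's inequality
$$
\tfrac18\le\big\|u^{2/p}-(u')^{2/p}\big\|\le2\|u-u'\|_2\|u+u'\|_2^{2/p-1}\le4\|u-u'\|_2.
$$
As $\Phi(\xi)^{1/2}=u$ and $\Phi(\eta)^{1/2}=\|\eta\|^{\gamma/2}u'$, it remains to apply~\eqref{eq:cone} in $\ell_2$.

(c) We have $\Gamma(\xi)^{1/p}=\alpha(1,\xi^\pm)$ and $\Gamma(\eta)^{1/p}=\alpha'(1,\eta^\pm)$, where $\alpha,\alpha'\in(0,1]$ are normalizing factors. So the upper bound follows from~\eqref{eq:cone}. Put $\delta=H_p(\Gamma(\xi),\Gamma(\eta))^{1/p}$, so that $|\alpha-\alpha'|\le\delta$. If $\|\xi\|\le8$ and $\delta\le1/18$, then $\alpha\ge1/9$, $\alpha'\ge1/18$, and
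$\alpha'\|\xi^\pm-\eta^\pm\|\le\delta+|\alpha-\alpha'|\|\xi\|\le9\delta$. This proves the lower bound.
\end{proof}

\subsection{The construction}
By rescaling, assume that $\|x_t-y_t\|\le1/2$ for all $x,y\in S$ and all $t$. Write $\Delta_j=2^{-j}$. Choose $J\in\N$ so that every nonzero $\|x_t-y_t\|$ is at least $4\Delta_J$. Fix an integer $L\ge2^{\gamma J+1}$ and put $\e=1/L$.

For each $x\in S$ we define the law $P_x$ of a random word over $\{0,\ldots,2d\}$, and we denote the corresponding expectation by $\E_x$. A \emph{history} is a prefix $h$ such that $P_z(h)>0$ for some $z\in S$. The laws are defined simultaneously for all $x\in S$, by specifying the distribution $K_h(x)$ of the letter that follows a history $h$.

The word is produced in stages $j=1,\ldots,J$. Each stage consists of $L$ rounds for each row $t\in\{1,\ldots,T\}$, in a fixed order, and each round produces two letters. If row $t$ has already fired (as defined next), both letters are $0$. Otherwise the round proceeds as follows, using points $c,a\in S$ that depend on the history but not on $x$.
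\begin{itemize}
\item The first letter is a \emph{test} of row $t$. With $\xi=(x_t-c_t)/\Delta_j$, its distribution is
$$
\big(1-\e\|\xi\|^\gamma,\ \e\Phi(\xi)\big).
$$
Note that $\e\|\xi\|^\gamma\le1/2$. We say that row $t$ \emph{fires} if this letter is not $0$.
\item If row $t$ has just fired, the second letter is a \emph{reading} of row $t$, and its distribution is $\Gamma((x_t-a_t)/\Delta_j)$. Otherwise the second letter is $0$.
\end{itemize}

To specify the \emph{center} $c$, attach to each history $h$ the probability measure on $S$ given by
$$
w_h(z)\eqdef\frac{\sqrt{P_z(h)}}{\sum_{z'\in S}\sqrt{P_{z'}(h)}}.
$$
We also keep a reference measure $\overline w$ on $S$, which is initially uniform. After each letter, if the new history $h$ satisfies $\|w_h-\overline w\|_1>1/2$, we replace $\overline w$ by $w_h$ and call this an \emph{update}. The center for a test of row $t$ is a minimizer over $z\in S$ of
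$$
\rad(z)\eqdef\min\big\{s\ge0:\ \overline w(\{z'\in S:\ \|z'_t-z_t\|\le s\})>1/2\big\}.
$$
Ties are always broken according to a fixed ordering of $S$. In particular, the center for a given row changes only at updates.

For $x\in S$, the two sets that define $\rad(x)$ and $\rad(c)$ intersect, so $\|x_t-c_t\|\le2\rad(x)$. The points $z$ with $\|z_t-x_t\|\ge\rad(x)$ have $\overline w$-measure at least $1/2$. Since $\|w_h-\overline w\|_1\le1/2$, it follows that before every test
\begin{equation}\label{eq:center}
\forall\,x\in S,\qquad w_h\big(\{z\in S:\ \|z_t-x_t\|\ge\tfrac12\|x_t-c_t\|\}\big)\ge\tfrac14.
\end{equation}

To specify $a$, let $\Lambda_t^j(z)$ be the sum of $\e(\|z_t-c_t\|/\Delta_i)^\gamma$ over all the tests of row $t$ performed in stages $i\le j$, each taken with its own center. For a reading of row $t$ in stage $j$, the point $a$ is a minimizer of $\Lambda_t^{j-1}$ over $S$, where $\Lambda_t^0=0$. This completes the definition of $P_x$.

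Each summand of $\Lambda_t^j(x)$ is the conditional probability under $P_x$ that row $t$ fires at the corresponding test. A row fires at most once, so
\begin{equation}\label{eq:hazard}
\E_x\big[\Lambda_t^j(x)\big]=P_x[\text{row $t$ fires in one of the first $j$ stages}]\le1.
\end{equation}
If row $t$ does not fire in the first $j\ge1$ stages, then it is tested $L$ times in stage $j$. In this case Minkowski's inequality gives
\begin{equation}\label{eq:minkowski}
\forall\,z,z'\in S,\qquad\frac{\|z_t-z'_t\|}{\Delta_j}\le\Lambda_t^j(z)^{1/\gamma}+\Lambda_t^j(z')^{1/\gamma}.
\end{equation}

Finally, let $P_x^j$ be the law under $P_x$ of the history at the end of stage $j$. Our embedding is $f(x)\eqdef\big(\Delta_j(P_x^j)^{1/p}\big)_{j=1}^J$, so that
\begin{equation}\label{eq:f}
\|f(x)-f(y)\|^p=\sum_{j=1}^J\Delta_j^pH_p(P_x^j,P_y^j).
\end{equation}

\begin{lemma}\label{lem:information}
Fix $x\in S$. Let $\pi_t$ be the probability under $P_x$ that row $t$ fires, and let $U$ be the number of updates. Then $\sum_{t=1}^T\pi_t\lesssim\log N$ and $\E_x[U]\lesssim\log N$.
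\end{lemma}

\begin{proof}
When $P_x(h)>0$, write $\Psi(h)=\sum_{z\in S}\sqrt{P_z(h)/P_x(h)}$. Initially $\Psi=N$, and the term $z=x$ shows that always $\Psi\ge1$. Hence the total expected decrease of $\log\Psi$ is at most $\log N$.

If $h'$ is obtained from $h$ by appending the next letter, then
$$
\E_x\Big[\frac{\Psi(h')}{\Psi(h)}\,\Big|\,h\Big]=1-\frac12\sum_{z\in S}w_h(z)H_2\big(K_h(x),K_h(z)\big).
$$
By Jensen's inequality, the conditional expected decrease of $\log\Psi$ is at least half of the sum on the right. This sum is always nonnegative. For a test of row $t$ in stage $j$, by~\eqref{eq:center} and Lemma~\ref{lem:mazur}(b) it is at least a constant multiple of $\e(\|x_t-c_t\|/\Delta_j)^\gamma$. Summing over all the letters and using~\eqref{eq:hazard} proves the first assertion.

For the second assertion, let $h$ be the history at the $k$th update (the empty history if $k=0$). Let $h'$ be the history at the next update, or the whole word if there is no further update. For $z$ in the support of $w_h$, put
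$$
g(z)=\sqrt{\frac{P_z(h')P_x(h)}{P_x(h')P_z(h)}}\qquad\text{and}\qquad G=\sum_zw_h(z)g(z)=\frac{\Psi(h')}{\Psi(h)}.
$$
Likelihood ratios are supermartingales under $P_x$, so $\E_x[g(z)^2|h]\le1$. Since $w_{h'}=w_hg/G$, the Cauchy--Schwarz inequality gives
$$
\|w_{h'}-w_h\|_1^2\le\sum_zw_h(z)\Big(\frac{g(z)}G-1\Big)^2=\frac1{G^2}\sum_zw_h(z)g(z)^2-1.
$$
If $I$ is the indicator of the event $U\ge k+1$, it follows that $\E_x[G^2(5/4)^I|h]\le1$. By Jensen's inequality, $\log(5/4)\E_x[I|h]\le-2\E_x[\log G|h]$. Taking expectations over the event $U\ge k$ and summing over $k\ge0$, we obtain $\log(5/4)\E_x[U]\le2\log N$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:max}}
Fix $x,y\in S$. We begin with the first inequality in~\eqref{eq:max}. Let $t$ be a row with $v_t>0$, and choose $k\in\{1,\ldots,J\}$ such that $v_t/8<\Delta_k\le v_t/4$. By~\eqref{eq:hazard} we have $P_x[\Lambda_t^k(x)\le8]\ge7/8$.

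Let $A$ be the event that $\Lambda_t^k(x)\le8$ and row $t$ does not fire in the first $k$ stages. On $A$, the estimate~\eqref{eq:minkowski} gives $\Lambda_t^k(y)\ge(4-8^{1/\gamma})^\gamma\ge16$. Hence $P_y[A]\le1/16$, by~\eqref{eq:hazard} applied to $y$. If $P_x[A]\ge1/4$, then merging shows that $H_p(P_x^k,P_y^k)\gtrsim1$, and we are done by~\eqref{eq:f}.

Suppose then that $P_x[A]<1/4$. For $j\le k$, let $\mathcal A_j$ be the set of histories that end with the firing of row $t$ in stage $j$ and satisfy $\Lambda_t^{j-1}(x)\le8$. Then
$$
\sum_{j=1}^k\sum_{h\in\mathcal A_j}P_x(h)\ge\frac58.
$$
The reading that follows $h\in\mathcal A_j$ satisfies $\|x_t-a_t\|\le8\Delta_j$. For $j=1$ this holds by our normalization. For $j>1$ it follows from~\eqref{eq:minkowski} for stage $j-1$, because $\Lambda_t^{j-1}(a)\le\Lambda_t^{j-1}(x)\le8$. Since also $v_t\le8\Delta_j$, Lemma~\ref{lem:mazur}(c) gives $H_p(K_h(x),K_h(y))\gtrsim(v_t/\Delta_j)^p$. No element of $\mathcal A_j$ is a prefix of another, so by merging and~\eqref{eq:cone},
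$$
H_p(P_x^j,P_y^j)\ge\sum_{h\in\mathcal A_j}H_p\big(P_x(h)K_h(x),P_y(h)K_h(y)\big)\gtrsim\frac{v_t^p}{\Delta_j^p}\sum_{h\in\mathcal A_j}P_x(h).
$$
Substituting this into~\eqref{eq:f} gives $\|f(x)-f(y)\|^p\gtrsim v_t^p$, as required.

For the second inequality in~\eqref{eq:max}, fix $\theta>0$ and write
$$
\Delta_*\eqdef2\gamma\max\{\theta,v_1,\ldots,v_T\},\qquad s_t\eqdef\min\{1,v_t/\theta\},\qquad\f_t\eqdef\f(v_t/\theta).
$$
With $\pi_t\le1$ as in Lemma~\ref{lem:information}, we have
\begin{equation}\label{eq:elementary}
v_t^ps_t^{\gamma-p}=\theta^p\f_t\qquad\text{and}\qquad\pi_t\max\{v_t,\theta\}^p\le\theta^p(\pi_t+\f_t).
\end{equation}
Since $H_p\le2$ for probability vectors, the terms of~\eqref{eq:f} with $\Delta_j<\Delta_*$ contribute at most a constant multiple of $\Delta_*^p\lesssim\gamma^p\theta^p(1+\sum_t\f_t)$. By Lemma~\ref{lem:chain} and the bound $\sum_{i\ge j}\Delta_i^p\le2\Delta_j^p$, the remaining terms contribute at most a constant multiple of
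\begin{equation}\label{eq:steps}
\E_x\Big[\sum_{j:\ \Delta_j\ge\Delta_*}\ \sum_{h}\Delta_j^pH_p\big(K_h(x),K_h(y)\big)\Big],
\end{equation}
where $h$ ranges over the prefixes of the random word that immediately precede a letter of stage $j$. Only the tests and readings of rows with $v_t>0$ contribute to~\eqref{eq:steps}. We shall show that each such row contributes at most a constant multiple of $\gamma^p\theta^p(\pi_t+\f_t)$. As $\sum_t\pi_t\lesssim\log N$, this will finish the proof.

By Lemma~\ref{lem:mazur}(c), the reading of row $t$ contributes $O(\pi_tv_t^p)$, which is acceptable by~\eqref{eq:elementary}.

Consider next a test of row $t$ in stage $j$, and write $u=\|x_t-c_t\|/\Delta_j$. For $\lambda,\mu\in[0,1/2]$, concavity gives $|(1-\lambda)^{1/p}-(1-\mu)^{1/p}|\le|\lambda^{1/p}-\mu^{1/p}|$. So, by merging, the letter $0$ contributes to $H_p(K_h(x),K_h(y))$ no more than all the other letters together. Lemma~\ref{lem:mazur}(a) now yields
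\begin{equation}\label{eq:test}
\Delta_j^pH_p\big(K_h(x),K_h(y)\big)\le2\e\gamma^pv_t^p\Big(u+\frac{v_t}{\Delta_j}\Big)^{\gamma-p}\lesssim\e\gamma^pv_t^pu^{\gamma-p}+\e\gamma^pv_t^p\Big(\frac{2\gamma v_t}{\Delta_j}\Big)^{\gamma-p}.
\end{equation}
For the last step, note that $u+v_t/\Delta_j\le\max\{(1+1/\gamma)u,2\gamma v_t/\Delta_j\}$.

Row $t$ is tested at most $1/\e$ times per stage, and $\gamma-p\ge1$. The last term of~\eqref{eq:test}, summed over the stages with $\Delta_j\ge\Delta_*$, is therefore at most
$$
2\gamma^pv_t^p(2\gamma v_t/\Delta_*)^{\gamma-p}\le2\gamma^pv_t^ps_t^{\gamma-p}=2\gamma^p\theta^p\f_t.
$$
It remains to bound the sum of $\e u^{\gamma-p}$ over the tests of row $t$. Put $\beta=s_t(\log N)^{-1/\gamma}$. The tests with $u\ge\beta$ contribute at most $\beta^{-p}\Lambda_t^J(x)$. For the others, the updates divide the process into at most $U+1$ intervals. In each interval the center is fixed, so $u$ doubles from one stage to the next, and the tests with $u<\beta$ contribute at most $2\beta^{\gamma-p}$. By~\eqref{eq:hazard} and Lemma~\ref{lem:information},
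\begin{align*}
v_t^p\,\E_x\Big[\sum_{\text{tests of row }t}\e u^{\gamma-p}\Big]&\lesssim v_t^p\big(\beta^{-p}\pi_t+\beta^{\gamma-p}\log N\big)\\
&=(\log N)^{p/\gamma}\big(\pi_t\max\{v_t,\theta\}^p+v_t^ps_t^{\gamma-p}\big)\lesssim\theta^p(\pi_t+\f_t),
\end{align*}
where the last step uses~\eqref{eq:elementary} and $\gamma\ge\log\log N$. This completes the proof of Proposition~\ref{prop:max}, and hence of Theorem~\ref{thm:pq}.\qed

\end{document}
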